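# The homeomorphism problem for compact orientable 3-manifolds is in NP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that deciding whether two triangulated compact orientable 3-manifolds are homeomorphic is in NP. The main step is to show that the 2-skeleton of a triangulation of a hyperbolic 3-manifold can be isotoped, and not merely homotoped, to have area linear in the number of tetrahedra. From this we obtain, for any two triangulations, subdivisions of polynomial size that contain the 1-skeleton of the same geometric cell decomposition.

## 1. Introduction

The problem **3-manifold homeomorphism** takes two triangulated compact orientable 3-manifolds and asks whether they are homeomorphic. Geometrisation makes it decidable. For closed manifolds, Kuperberg [Ku] bounded its running time by a tower of exponentials of fixed but unspecified height. In the other direction, Lackenby [L1] showed that it is at least as hard as graph isomorphism. Jackson [Ja] asks whether it lies in NP. We show that it does.

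**Theorem 1.1.** *The problem 3-manifold homeomorphism is in NP. So is the problem of deciding whether two compact oriented 3-manifolds are related by an orientation-preserving homeomorphism.*

The manifolds may be closed or have boundary of any genus, and they need not be irreducible. Trying every certificate gives the following.

**Corollary 1.2.** *For inputs with $t$ tetrahedra, 3-manifold homeomorphism can be decided in polynomial space, and hence in time $2^{t^{O(1)}}$.*

Membership in NP was known for restricted classes; see [TT, §1.2] for a recent summary. Ivanov [Iv] and Schleimer [Sc] treated the 3-sphere, Lackenby and Schleimer [LS] the elliptic manifolds, and Jackson [Ja] the Seifert fibered spaces with boundary. Lackenby [L4] proved that recognising any one fixed link is in NP, and Baroni [Ba] that deciding fibredness is in NP. We use the results of [Iv, Sc, LS, Ja].

The certificates of [LS] and [Ja] rest on finding core curves or singular fibers in a small subdivision of the given triangulation. We do the same for the whole 1-skeleton of a geometric cell decomposition, using the following estimate.

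**Theorem 1.3.** *Any triangulation of a closed orientable hyperbolic 3-manifold can be ambiently isotoped so that each of its triangles has area less than $8$.*

Straightening gives such a bound up to homotopy, but it destroys the triangulation, since edges may be knotted or linked. We instead pull the 1-skeleton tight without letting it cross itself. We then show that the universal cover of its complement collapses onto a CAT(−1) complex in which all the edges are geodesics.

Several ingredients have precedents. The finiteness argument for the tightened graph adapts that of Allard and Almgren [AA]. Curvature bounds for infinite branched covers go back to Gromov and are studied by Panov and Petrunin [PP]. Controlling surfaces in the complement of geodesics is the idea of the shrinkwrapping of Calegari and Gabai [CG] and of Soma [So]. Our treatment of the JSJ tori uses Lackenby's parallelity bundles and annular simplifications [L5].

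Section 2 collects background. In Section 3 we prove the area bound, in a form that also covers manifolds with boundary and closed Seifert fibered spaces. In Section 4 we compare two triangulations with one randomly chosen cell decomposition. Sections 5 and 6 give certificates for the geometric pieces, and Section 7 assembles them. Appendix A explains how we cut along normal surfaces. We make no claim about co-NP or about non-orientable manifolds.

## 2. Background and conventions

### 2.1. Computational complexity

An object is *short* if it is described by a number of bits polynomial in the size of the input. Linear algebra over $\mathbb Z$ and $\mathbb Q$ takes polynomial time, and a solvable short linear system has a short solution. In particular we can compute homology, induced maps and cup products.

A family of true statements is *certifiable* if there is a polynomial-time verifier that accepts each of them with a short certificate. The verifier must never accept a false statement, whether or not the input belongs to the family.

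**Theorem 2.1.** *The following are certifiable.*

1. *That a triangulated manifold is $S^3$, $B^3$, $S^1\times D^2$, $T^2\times I$ or $K\tilde\times I$* [Iv, Sc, L2, HH]; *see also* [Ja, Proposition 6.7].
2. *That a closed curve in the boundary of a triangulated 3-manifold is contractible in the manifold* [CLMP, Theorem 1].
3. *That a triangulated manifold is elliptic, together with its unoriented homeomorphism type* [LS, Theorems 1.1 and 1.2].

### 2.2. Triangulations and normal surface theory

After two barycentric subdivisions we may assume that triangulations are simplicial.

Let $\mathcal X$ be a regular cell complex. A simplicial complex *refines* $\mathcal X$ if its simplices are assigned to cells of $\mathcal X$ as follows. For each cell $\sigma$, the simplices assigned to $\sigma$ and its faces form a ball of dimension $\dim\sigma$, whose boundary consists of those assigned to proper faces. A refinement is homeomorphic to $\mathcal X$, cell by cell. By Theorem 2.1(1), refinement is certifiable.

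**Proposition 2.2.** *Let $M$ have a triangulation with $t$ tetrahedra. Each of the following can be chosen to be a normal surface with $O(t)$ components and weight $2^{O(t^2)}$.*

1. *A system of spheres cutting $M$ into punctured irreducible manifolds.*
2. *If $M$ is irreducible, a system of discs cutting it into $\partial$-irreducible manifolds.*
3. *If $M$ is irreducible and $\partial$-irreducible, its JSJ tori.*
4. *If $M$ is closed, irreducible and toroidal, some essential torus.*
5. *If $M$ is Seifert fibered with non-empty boundary, and is not $S^1\times D^2$, $T^2\times I$ or $K\tilde\times I$, a system of vertical annuli cutting it into solid tori (after one barycentric subdivision).*

Parts (1), (2) and (4) are due to Jaco and Tollefson [JT, §§5–6]; see [Ku, §8.2] for the first two as stated here, and [Ki] for another construction of the spheres. Part (3) is due to Mijatović [Mi]; see [L3, Theorem 6.13]. Part (5) is [Ja, Corollary 5.8].

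**Lemma 2.3.** *Let $F$ be a normal surface in a triangulated oriented manifold $M$ whose components are spheres, discs, annuli or tori. Suppose that some of its normal discs are marked, including one in each component of $F$ and one meeting each component of $\partial F$.*

*Then an oriented triangulation of $M\backslash\backslash F$ can be built in time polynomial in $t$, $\log w(F)$ and the number of marked discs. The copies of $F$ and of the marked discs are subcomplexes of it. The construction records how the copies of the marked discs are matched, and which component of $\partial M$ each remaining part of the boundary comes from.*

This is a small variation on [L2, Theorem 9.2] and [Ja, Lemma 6.6]; see Appendix A.

### 2.3. Geometric decomposition

A *patterned manifold* is a pair $(N,P)$, where $P\subset\partial N$ is a union of disjoint annuli and tori. Write $\partial_0N$ for the closure of $\partial N-P$. Write $DN$ for the double of $N$ along $\partial_0N$, with $DN=N$ if $\partial_0N$ is empty.

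A *boundary identification* $g$ from $(N,P)$ to $(N',P')$ consists of:

- an isotopy class of orientation-preserving homeomorphisms $P\to P'$;
- a bijection between the components of $\partial_0N$ and those of $\partial_0N'$.

We record the first by a matrix on each torus and a bijection of boundary circles on each annulus. We say that $g$ *extends* if it is induced by an orientation-preserving homeomorphism of pairs.

Let $M$ be irreducible, $\partial$-irreducible and not a ball, with pattern the union of its boundary tori. Take the JSJ tori of $DM$; for a Sol manifold, take its unique essential torus. PL least-area representatives of these tori are disjoint or equal [JR], so they can be chosen invariant under the reflection. Their intersection with $M$ is the *canonical surface* $F$, a union of annuli and tori that is unique up to isotopy. By Proposition 2.2(3) and (4), it has a normal representative of weight $2^{O(t^2)}$.

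Give each component $N$ of $M\backslash\backslash F$ the pattern formed by the copies of $F$ and the boundary tori of $M$. By geometrisation (see [Bo2, MS, AFW]), either $M$ is a closed Seifert fibered space or each piece is of one of three kinds.

- **Hyperbolic:** the interior of $DN$ has a finite-volume hyperbolic metric in which $\partial_0N$ is totally geodesic.
- **Seifert:** $N$ is Seifert fibered with non-empty boundary, and $\partial_0N$ is a union of vertical annuli.
- **$I$-bundle:** $N$ is an $I$-bundle over a surface of negative Euler characteristic, with vertical boundary $P$.

### 2.4. Conventions and notation

From now on all 3-manifolds are compact and oriented. Homeomorphisms between them preserve orientation unless we say otherwise. We write $K$ for the Klein bottle and $M\backslash\backslash F$ for the result of cutting $M$ along $F$. The letter $C$ denotes a universal constant that may change from line to line. Lengths and areas of maps are counted with multiplicity.

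## 3. Pulling a triangulation tight

### 3.1. Two geometric settings

In Sections 3 and 4, $\mathcal T$ is a triangulation of $(N,P)$ with at most $t$ tetrahedra, and we are in one of two cases. In each there is a map $p\colon N\to O$ to a compact hyperbolic space, which is fixed independently of $\mathcal T$.

**Case (H): $(N,P)$ is hyperbolic.** Fill the cusps of $DN$ symmetrically. For the tori of $P$, use long slopes. For the double of an annulus of $P$, use an orbifold filling of large order along the double of a spanning arc.

By hyperbolic Dehn surgery [Th], the result is a closed hyperbolic orbifold on which the reflection acts isometrically, and the cores of the fillings are very short geodesics. Let $O$ be the half corresponding to $N$, and let $\kappa$ be the union of the cores in $O$. Then $O$ is a convex hyperbolic manifold. Its boundary is totally geodesic, except for corners along components of $\kappa$.

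Replacing $\kappa$ by its space of unit normal vectors recovers $(N,P)$. Let $p$ be the map collapsing $P$ back onto $\kappa$. The volume of $O$ is $O(t)$, by the simplicial volume bound [Th, Chapter 6].

**Case (S): $N$ is a closed Seifert fibered space with hyperbolic base orbifold $O$.** Here $p$ is the fibration, and $P$ and $\kappa$ are empty. Choose a metric on $O$ with a pants decomposition whose cuffs have length one. The closed geodesics of $O$ then have length bounded below by a universal constant. The area of $O$ is $O(t)$, by Kneser–Haken finiteness applied to the tori over the cuffs.

We first straighten the boundary in case (H). Subdivide $\mathcal T$ and shrink the annuli of $P$, so that every interior edge of such an annulus spans it and $\partial P$ is a full subcomplex of $\partial_0N$. This takes polynomial time and enlarges $\mathcal T$ by a bounded factor.

A simplicial triangulation of a closed non-positively curved surface is isotopic to a geodesic one, obtained by minimising energy [CdV]. Apply this to the flat tori of $P$. Apply it also to the doubles of the components of $\partial_0N$, where the minimiser is unique and hence symmetric. Finally, straighten the spanning edges in the annuli. Now $p$ sends each edge of $\partial N$ monotonically along a geodesic of $O$, or to a point.

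### 3.2. Tight position

Let $\Delta$ be the union of the edges of $\mathcal T$ not contained in $\partial N$. A *position* of $\Delta$ is its image under an isotopy of $N$ fixing $\partial N$. Its *length* is the length of its image under $p$. Let $L$ be the infimum of these lengths. Some isotopies below slide $\partial N$ within itself while fixing the vertices of $\mathcal T$. This sliding can be undone in a thin collar without affecting $\Delta$.

Let $\tau$ be a geodesic triangulation of $O$ in which $\kappa$, the cone points, and the images of the vertices and edges of $\partial N$ are subcomplexes. Thickening its simplices divides $O$ into handles, and we use the same word for their preimages in $N$.

Let $q\colon O\to O$ be a smooth map that preserves each simplex, collapses each 0-handle to its vertex and each 1-handle onto its edge, and is a homeomorphism elsewhere. We take $q$ to be the limit of a smooth isotopy that thins these handles. Put $\Phi=q\circ p$.

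A position is *carried* by $\tau$ if it lies in the 0- and 1-handles and meets each 1-handle in parallel strands. It may be tangled arbitrarily inside the 0-handles. Its *carried length* is $\sum_e w_e\ell(e)$, where $w_e$ strands run along the edge $e$ of $\tau$. This is a limit of lengths of positions, so it is at least $L$. The position is *tight* if equality holds.

**Lemma 3.1.** *For some $\tau$ there is a tight position.*

*Proof.* Take positions $\Delta_k$ with lengths tending to $L$, and parametrise the images of their edges at constant speed. After passing to a subsequence, these images converge uniformly to a map $\gamma\colon\Delta\to O$, and their length measures $m_k$ converge to a measure $m$.

Fix $x\in O$, and let $B_r$ be the ball of small radius $r$ about $x$. Let $n_k(r)$ count the points of $\Delta_k$ over the sphere of radius $r$. Put $n(r)=\liminf_k n_k(r)$ and $f(r)=m(B_r)$.

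Radial contraction of $B_r$ lifts to an isotopy of $N$. It replaces the part of $\Delta_k$ over $B_r$ by an arbitrarily short tangle and $n_k(r)$ radial strands. Since the sequence is minimising, $f(r)\le rn(r)$ for almost every $r$. The coarea formula and Fatou's lemma give $f'(r)\ge n(r)$. So $f(r)/r$ is non-decreasing; let $\theta$ be its limit at $0$.

Suppose that $f(r)/r>\theta$ for all $r>0$. Then the integer $n(r)$ is almost always at least $\lfloor\theta\rfloor+1$. This gives $f(r)/r\ge\lfloor\theta\rfloor+1$, which is absurd. Hence $f(r)=\theta r$ for all $r$ up to some $r_0>0$.

It follows that $\int_0^r n\ge f(r)$, so in the limit radial motion accounts for all the length. Therefore $\gamma$ sends each component of $\gamma^{-1}(B_{r_0}-x)$ into a single radius. The components that reach $x$ use at most $\theta$ directions, since each direction contributes at least one to $\theta$. Only finitely many other components meet $B_{r_0/2}$, since each has length at least $r_0/2$ or is a whole component of $\Delta$. Thus the image of $\gamma$ is a finite union of radii near $x$. By compactness it is a finite geodesic graph, which we include in $\tau$.

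Take thin handles, and take $k$ so large that $\Delta_k$ lies in the 0- and 1-handles. In each 1-handle choose a cross-section meeting $\Delta_k$ least often, and stretch it over the whole handle. This gives carried positions whose carried lengths tend to $L$. Only finitely many sums $\sum w_e\ell(e)$ are below $L+1$, so one of these positions is tight. ∎

Fix a tight position. For a simplex $\sigma$ of $\tau$, let $H_\sigma$ be its handle in $N$ with $\Delta$ removed.

For a vertex $v$, let $S_v$ be the frontier of its 0-handle, and let $\Theta_v$ be the space of directions of $O$ at $v$. In case (H), $\Theta_v$ is a round sphere, hemisphere or lune. In case (S), it is a circle of length $2\pi/\alpha$, where $\alpha$ is the multiplicity of the fiber over $v$. Collapsing the cross-sections of the 1-handles gives a map $S_v\to\Theta_v$. We measure curves in $S_v$ by their images under this map.

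**Lemma 3.2.** *Let $R\subset S_v$ be a disc whose interior meets $\Delta$ and whose boundary misses $\Delta$ and has length $\ell<2\pi$. In case (H), assume that $R$ maps into an open hemisphere. Then $\partial R$ does not bound a disc in $H_v$.*

*Proof.* Make the handles very thin, so that near $v$ the graph consists of radial strands leading to a tiny tangle. Increase $\ell$ slightly to absorb the error. We first find a point $u\in R$ that is joined to every point of $R$ by a path in $R$ of length at most $\ell/4$.

In case (H), we may take $R$ to be a polygon in an open hemisphere. Its diagonals cut it into convex triangles, so it is CAT(1) by Reshetnyak's gluing theorem. Choose points $a,b$ that bisect $\partial R$, and let $u$ be the midpoint of the geodesic in $R$ between them. Each $z\in\partial R$ satisfies $d(z,a)+d(z,b)\le\ell/2$. Comparison with a spherical triangle gives $d(z,u)\le\ell/4$. Every geodesic from $u$ extends to $\partial R$, so the bound holds throughout $R$.

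In case (S), collapse each arc in which $R$ meets a fiber. The quotient is a tree, and $\partial R$ runs twice over each edge. The tree therefore has total length $\ell/2$, and we take $u$ over its centre.

In both cases the paths from $u$ to the points of $R\cap\Delta$ do not cross, and we perturb them to be disjoint.

Suppose that $\partial R$ bounds a disc in $H_v$. This disc and $R$ bound a ball that contains part of the tangle and misses $\partial N$. Shrink that part, and move it to a small distance $s$ from $v$ in the direction $u$. Join it to $R\cap\Delta$ by strands lying in the cones over our paths. The rest of the tangle stays at $v$, and its radial strands miss the cone over $R$. So this is an isotopy of $\Delta$.

The cone over each path unfolds to a sector of angle at most $\ell/4<\pi/2$. By the law of cosines, each moved strand can be made shorter by an amount proportional to $s$. The gain does not depend on the thickness of the handles. For thin enough handles we obtain a position of length less than $L$, a contradiction. ∎

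In case (S), let $A=S_v-\Delta$. In case (H), let $A$ be the part of $S_v-\Delta$ over a round cap of radius less than $\pi/2$, whose boundary avoids the directions of the edges of $\tau$.

**Lemma 3.3.** *A loop in $A$ of length less than $2\pi$ that is null-homotopic in $H_v$ is null-homotopic in $A$.*

*Proof.* We use the usual planarity argument for the loop theorem. Suppose that some loop is a counterexample. Remove small discs about the punctures of $A$. Choose a Riemannian metric on $A$ with convex boundary that dominates our length, and in which the loop is still shorter than $2\pi$.

Let $c$ be a shortest loop that is essential in $A$ and trivial in $H_v$. It is a closed geodesic. Its lifts to the universal cover of $H_v$ are closed, and they are embedded by minimality.

The boundary of a simply connected 3-manifold is planar, so two lifts that cross do so at least twice. Two crossing points divide each lift into two arcs. Let $a$ and $b$ be the shorter arcs, with $a$ no longer than $b$, and let $b'$ be the complement of $b$ in its lift. One of $a\cup b$ and $a\cup b'$ is essential in the cover of $A$. Both have corners and are no longer than $c$, contradicting minimality.

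So the image of $c$ is a simple closed curve. By the loop theorem it bounds a disc in $H_v$.

This curve bounds a disc $R$ in $S_v$, lying over the cap in case (H). Indeed, in case (H) the only alternative is a meridian of $\kappa$, which is essential in $H_v$. In case (S) the only alternative is a meridian of the solid torus over the 0-handle, which has length at least $2\pi$. The disc $R$ meets $\Delta$, since $c$ is essential in $A$. This contradicts Lemma 3.2. ∎

### 3.3. A CAT(−1) development

Put $G_\sigma=\pi_1(H_\sigma)$. If $\dim\sigma\ge2$, this group is trivial in case (H). In case (S) it is generated by the regular fiber, which has infinite order in $\pi_1(N)$.

Loops in a cross-section of a 1-handle have length zero. So Lemma 3.3 shows that $G_e\to G_v$ is injective whenever $v$ is an endpoint of the edge $e$. The groups $G_\sigma$ therefore form a complex of groups over $\tau$, with fundamental group $\pi_1(N-\Delta)$.

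**Proposition 3.4.** *This complex of groups is developable, and its simply connected development $X$ is CAT(−1).*

*Proof.* By [BH, Theorem III.$\mathcal C$.4.17 and §II.5], it suffices to show that no link in a local development contains a closed local geodesic of length less than $2\pi$.

In case (H), the link of an edge is a union of covers of an arc or of a circle of length $2\pi$, so it satisfies this condition.

Now consider the link $\mathrm{Lk}$ of a vertex over $v$. It is obtained from the preimage of $S_v-\Delta$ in the universal cover of $H_v$, by collapsing each component of the preimage of each point of $\Theta_v$. A loop in $\mathrm{Lk}$ therefore gives a loop in $S_v-\Delta$ of the same length that is trivial in $H_v$.

In case (S), $\mathrm{Lk}$ is a graph. By Lemma 3.3 every loop of length less than $2\pi$ in it is null-homotopic, as required.

In case (H), let $c$ be a closed local geodesic in $\mathrm{Lk}$ of length less than $2\pi$. Its image in $\Theta_v$ lies in an open hemisphere, and hence in a cap as above. By Lemma 3.3, $c$ lifts to a closed local geodesic in the simply connected development of this cap with respect to $\pi_1(A)$.

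Give the cap a Euclidean metric by gnomonic projection. The development is then CAT(0), because its vertex links are covers of arcs or of circles of length $2\pi$. Gnomonic projection preserves straight lines and half-turns, so it preserves local geodesics. But a CAT(0) space has no closed local geodesic. ∎

The natural map $X\to O$ is an isometry on each simplex. The map $\Phi$ lifts to an equivariant map $\tilde\Phi$ from the universal cover of $N-\Delta$ to $X$, whose fibers are simply connected.

Let $W$ be the handlebody obtained by deleting from $N$ a very thin neighbourhood of the 1-skeleton of $\mathcal T$. It is homotopy equivalent to $N-\Delta$. Each face of $\mathcal T$ gives a disc in $W$, whose boundary has three *sides*, each running along an edge.

**Lemma 3.5.** *Every lift of a side maps monotonically onto a geodesic of $X$, possibly a point.*

*Proof.* A side along an edge of $\partial N$ already maps to a geodesic of $O$, so it lifts to one in $X$.

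Consider a side along an edge of $\Delta$. Its image is an edge path in $X$. If this path is not constant, it is fixed by a meridian $\mu$ of that edge of $\Delta$. The element $\mu$ is non-trivial, since it is represented by a loop about a puncture in some $G_e$.

Let $e_1$ and $e_2$ be consecutive edges of the path. If $e_1=e_2$, then loops about two different punctures of one cross-section are conjugate in its fundamental group, up to inversion. This is impossible in a punctured disc or annulus.

If $e_1\neq e_2$ and the angle between them is less than $\pi$, then $\mu$ fixes the unique shortest path between them in the link. So $\mu$ fixes a simplex of dimension at least two. This is also impossible, because the stabiliser of such a simplex injects into $\pi_1(N)$, where $\mu$ is trivial.

The path is therefore a local geodesic, and hence a geodesic. ∎

### 3.4. Faces of small area

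We measure the area of a singular disc in $W$ by composing it with $\Phi$. Thus the 0- and 1-handles contribute no area.

**Lemma 3.6.** *Let $c$ be a loop in the universal cover of $W$, and let $\epsilon>0$.*

1. *If $\tilde\Phi(c)$ is a geodesic triangle, then $c$ bounds a singular disc of area at most $2\pi+\epsilon$.*
2. *If $\tilde\Phi(c)$ consists of arcs in two geodesics issuing from one point, together with other arcs of total length $\lambda$, then $c$ bounds a singular disc of area at most $2\lambda+\epsilon$.*

*Proof.* By Reshetnyak's majorisation theorem [Re], a closed curve in $X$ bounds a 1-Lipschitz image of a convex region of $\mathbb H^2$. A hyperbolic triangle has area at most $\pi$, and the geodesic cone over a curve in $\mathbb H^2$ has area at most the length of that curve. So $\tilde\Phi(c)$ bounds a Lipschitz disc in $X$ of area at most $\pi$ in (1). In (2), coning from the given point gives a disc of area at most $\lambda$.

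It remains to lift this disc. Over the complement of the 1-skeleton of $X$, the map $\tilde\Phi$ is a homeomorphism or a trivial line bundle. So the disc lifts there, with the same area. Over each component of a thin regular neighbourhood of the 1-skeleton, $\tilde\Phi$ induces an isomorphism of fundamental groups, because its fibers are simply connected. So the lift can be completed above this neighbourhood.

Now push everything above the neighbourhood into the 0- and 1-handles. If the neighbourhood is thin enough, this at most doubles the area elsewhere, and the track of $c$ has area less than $\epsilon$. ∎

Lift a face $D$ and map it to $X$, where its boundary becomes a geodesic triangle with vertices $x,x',x''$. Put
$$r_x=\tfrac12\big(d(x,x')+d(x,x'')-d(x',x'')\big).$$
The *$s$-leg* of $D$ at $x$ is the set of points of $D$ whose image is at distance less than $r_x-s$ from $x$.

**Proposition 3.7.** *For each $\epsilon>0$, the triangulation $\mathcal T$ can be isotoped, keeping $\Delta$ tight, so that every face has area less than $8$ and every $s$-leg has area at most $\epsilon+Ce^{-s/C}$.*

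*Proof.* Faces in $\partial N$ map onto hyperbolic triangles or into $\kappa$, and both estimates are elementary for them.

For the other faces, arrange that $\Phi$ is constant along the collar lines of $\partial W$. Add to the pullback of the metric of $O$ a small multiple of a Riemannian metric with convex boundary. The sum is a Riemannian metric with convex boundary. By Meeks and Yau [MY1], the boundaries of the faces span disjoint embedded discs that have least area among all singular discs. As $W$ is irreducible, these discs are ambiently isotopic to the faces. We take them as the new faces.

If the added multiple is small enough, the Riemannian area of each face $D$ is within $\epsilon/2$ of the infimum of the $\Phi$-areas of singular discs with boundary $\partial D$. We may assume $\epsilon<1$. Lemmas 3.5 and 3.6(1) then give the first estimate.

Distance from $x$ is a 1-Lipschitz function on $D$, and it is at least $r_x$ on the opposite side. Choose a smooth function $f$ within $1$ of it, with $|\nabla f|\le2$. For $r<r_x-1$, let $a(r)$ be the Riemannian area of $\{f<r\}$, and let $\lambda(r)$ be the length of $\{f=r\}$.

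For a regular value $r$, filling in the holes of $\{f<r\}$ gives disjoint subdiscs of $D$. Their boundaries lie in $\{f=r\}$ and in the two sides through $x$. Replace these subdiscs using Lemma 3.6(2). Since $D$ is almost minimising,
$$a(r)\le 2\lambda(r)+\epsilon .$$
The coarea formula gives $\lambda(r)\le2a'(r)$ almost everywhere. So $a-\epsilon\le4a'$. Integrating this inequality, and using $a<8$, gives the second estimate. ∎

*Proof of Theorem 1.3.* For a closed hyperbolic manifold, $\Phi=q$. Apply Proposition 3.7, and then follow the isotopy whose limit is $q$ for long enough. ∎

## 4. A common subcomplex for two triangulations

### 4.1. A random cell decomposition

We construct a random version of the Jørgensen–Thurston decomposition of $O$. In case (H) we choose the following objects in the closed double and intersect them with $O$. In case (S), "plane" means geodesic line.

The Margulis lemma gives a universal $\delta>0$ and a family of *tubes* with the following properties.

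- The tubes have radius at least $\delta$, and their $\delta$-neighbourhoods are disjoint.
- The injectivity radius is at least $\delta$ outside them.
- In case (H), they are round neighbourhoods of closed geodesics, including every component of $\kappa$, and the family is invariant under the reflection.
- In case (S), they are round discs about the cone points.

The principal curvatures of their boundaries lie between $\tanh\delta$ and $\coth\delta$. A ball of radius $\delta/4$ centred outside the tubes meets at most one sheet of the mirror. Otherwise a product of two reflections would move its centre too little.

Fix a universal $\eta>0$ much smaller than $\delta$. Choose an $\eta$-net in the boundary of each tube. For each net point, choose a plane perpendicular to the outward normal, at a uniformly random distance in $[\eta,2\eta]$. These planes cut out a convex polyhedral neighbourhood of the tube. By strict convexity, its faces have diameter $O(\sqrt\eta)$.

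Choose also an $\eta$-net outside the tubes. About each of its points choose a small cube, or a square in case (S). Its faces are perpendicular to fixed orthogonal axes through the point, at uniformly random distances in $[2\eta,3\eta]$. All random choices are independent.

Order the cubes. Cut each cube along the planes of the other cubes that meet it, and of the faces of polyhedral tubes that meet it. Keep the pieces that lie outside the polyhedral tubes and outside the earlier cubes. These pieces and the polyhedral tubes divide $O$ into $O(t)$ convex *regions*, with boundedly many near any point.

The codimension-one intersections of pairs of regions are small convex polygons, or segments in case (S). We call them *sheets*, and write $\mathcal K$ for their union. Let $\Gamma$ be the union of those sides of sheets that do not lie in $\partial O$. In case (S), $\Gamma$ is the set of endpoints of the sheets. Every point of $\Gamma$ lies on two of the random planes.

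**Lemma 4.1.** *For a smooth map of a surface to $O$, the expected number of preimages of $\Gamma$ is at most $C$ times its area. So is the expected length of the image of the preimage of $\mathcal K$. For a curve in $O$, the expected number of intersections with $\mathcal K$ is at most $C$ times its length.*

*Proof.* Each plane is used only in a small ball. There it is a level set of a smooth 1-Lipschitz function, namely projection to a fixed geodesic, at a level chosen uniformly from an interval of length $\eta$. The balls have bounded overlap. Apply the area and coarea formulas to these functions, singly and in pairs. ∎

We use the same names for the preimages of the regions, the sheets, $\mathcal K$ and $\Gamma$ in $N$. Almost surely $\mathcal K$ is transverse to $\tau$, and then its preimages under $p$ and under $\Phi$ are isotopic in $(N,P)$. The construction has the following properties.

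**(K1)** The regions are irreducible, and the regions and sheets are $\pi_1$-injective in $N$. This follows from convexity, together with the fact that the regions about $\kappa$ are collars of $P$.

**(K2)** The complex $\mathcal K$ is connected, and no component of $\Gamma$ lies in a ball. In case (H), the frontier of each region is connected and carries its fundamental group, so $\Gamma$ is connected and carries $\pi_1(O)$. In case (S), the components of $\Gamma$ are regular fibers.

**(K3)** In case (H), each sheet is a disc meeting $\partial N$ in at most one arc. The doubled regions in $DN$ are balls, solid tori, and collars of the components of $\partial DN$.

### 4.2. Bounding the intersections

Let $\Sigma$ be the 2-skeleton of $\mathcal T$, in general position with respect to $\mathcal K$. For each tetrahedron $B$, the set $\mathcal K\cap\partial B$ is a graph. Its *vertices* are its points on $\Gamma$ or on edges of $B$. A component of this graph is *exceptional* if it contains a point of $\Gamma$.

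**Lemma 4.2.** *Let $\mathcal T$ and $\mathcal T'$ be triangulations of $(N,P)$ with at most $t$ tetrahedra. There is a single choice of $\mathcal K$ such that each triangulation can be isotoped so that its exceptional components have $O(t^2)$ vertices in total.*

*Proof.* Put $\mathcal T$ in the position of Proposition 3.7. Take $\epsilon$ small and $s=O(\log t)$, so that the expected number of points of $\Gamma$ in $s$-legs is at most $1/10$. By Lemma 4.1 and Markov's inequality, there is a constant $C_0$ such that each of the following holds with probability at least $9/10$:

1. $\Gamma$ misses all the $s$-legs;
2. $\Gamma$ meets $\Sigma$ at most $C_0t$ times;
3. $\mathcal K\cap\Sigma$ has length at most $C_0t$.

Lift a tetrahedron $B$ and map it to $X$. On each side $[x,x']$ of each face, mark the point at distance $r_x$ from $x$. Let $J_B$ be the part of the edges of $B$ within distance $s+2C_0t$ of a marked point. The edges are geodesics, so $J_B$ has length $O(t)$. It does not depend on $\mathcal K$. Hence, with probability at least $9/10$:

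4. $\mathcal K$ crosses the sets $J_B$ a total of $O(t^2)$ times.

With positive probability, all four statements hold for both triangulations. Fix such a $\mathcal K$.

Consider an exceptional component in $\partial B$, containing a point $y$ of $\Gamma$ in a face $D$. If it meets an edge of $B$, then it meets a side $[x,x']$ of $D$, at a point $z$ within distance $C_0t$ of $y$. By (1),
$$d(x,z)\ge r_x-s-C_0t\quad\text{and}\quad d(x',z)\ge r_{x'}-s-C_0t.$$
Since $r_x+r_{x'}=d(x,x')$, the point $z$ is within $s+C_0t$ of the marked point on that side. By (3), the component meets the edges of $B$ only in $J_B$. Now (2) and (4) give the bound. ∎

### 4.3. Building the subdivision

Lemma 4.2 does not yet control knotting inside the tetrahedra. We remove it with the following move.

**Lemma 4.3.** *Let $D$ be an embedded disc in $N$ that meets $\Sigma$ transversely and has boundary disjoint from $\Sigma$. Suppose that $D$ lies in a sheet, or that its interior misses $\mathcal K$. If $D$ meets $\Sigma$, there is an isotopy of $\Sigma$ that reduces the number of components of $D\cap\Sigma$ and changes $\mathcal K\cap\Sigma$ only by deleting components. The moved part of $\Sigma$ ends up in a thin collar of a subdisc of $D$.*

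*Proof.* The curve $\partial D$ lies in a tetrahedron $B$. Let $B^\circ$ be a slightly smaller ball containing $\partial D$. Choose an innermost component of $D-B^\circ$. Its outer boundary bounds a subdisc $D_1\subset D$ that meets $\Sigma$, and whose interior meets $B^\circ$ only in discs. So $\partial D_1$ bounds a disc $D_2\subset B^\circ$ with interior disjoint from $D_1$.

The sphere $D_1\cup D_2$ bounds a ball $Z$, as $N$ is irreducible. Since $D_2$ misses $\Sigma$, we can push $\Sigma\cap Z$ across $D_1$ into a thin collar of $D_1$ outside $Z$. This collar misses $\mathcal K$. The move deletes exactly the components of $\mathcal K\cap\Sigma$ and of $D\cap\Sigma$ that lie in $Z$. ∎

Let $Y$ be a thin regular neighbourhood of $\Gamma$. Fix a regular cell structure $\mathcal Y$ on $Y$ with $O(t)$ cells. We require it to be a product along each edge of $\Gamma$, and to have $\mathcal K\cap\partial Y$ and $Y\cap\partial N$ as subcomplexes.

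**Proposition 4.4.** *With $\mathcal K$ as in Lemma 4.2, each of $\mathcal T$ and $\mathcal T'$ has, after an isotopy, a refinement of size polynomial in $t$ in which $Y$ is a subcomplex refining $\mathcal Y$.*

*Proof.* Start with the position given by Lemma 4.2. Among the isotopies that change $\mathcal K\cap\Sigma$ only by deleting components, choose one leaving the fewest components. The bound of Lemma 4.2 still holds.

**Claim 1.** *Each sheet meets each tetrahedron in discs.*

Otherwise some component of the intersection contains an essential simple closed curve. This curve is trivial in $N$, so by (K1) it bounds a disc in the sheet. That disc meets $\Sigma$, and Lemma 4.3 contradicts minimality.

**Claim 2.** *After a further isotopy that does not change $\mathcal K\cap\Sigma$, each region meets each tetrahedron in balls.*

Consider the components of the frontier of a region, cut along $\Sigma$. Their fundamental groups map trivially to $\pi_1(N)$, so they are planar. By (K1) and Dehn's lemma, their boundary curves, pushed slightly off $\Sigma$, bound disjoint discs in the region. Apply Lemma 4.3 repeatedly to make all these discs disjoint from $\Sigma$. By minimality, $\mathcal K\cap\Sigma$ does not change.

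Let $Q$ be a component of the intersection of a region with a tetrahedron $B$. Extend the discs lying in $Q$ to properly embedded discs in $B$, and cut $Q$ along them. Each resulting piece is of one of two kinds.

- It is a component of $B$ cut along discs, and hence a ball.
- It is bounded by one planar frontier component and its discs. This sphere bounds a ball in $B$, which by (K2) is on the side away from $\mathcal K$.

Each disc separates $B$, so these balls are glued in the pattern of a tree. Hence $Q$ is a ball, proving the claim.

By Claim 2, every simple closed curve in $\partial B-\mathcal K$ bounds a disc in $B-\mathcal K$. So each component of $\mathcal K\cap B$ meets $\partial B$ in a connected set. If the component meets $\Gamma$, then by (K2) this set is an exceptional component of $\mathcal K\cap\partial B$. Therefore the components that meet $\Gamma$ have $O(t^2)$ cells in total, counted with their sides.

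Every other component of $\mathcal K\cap B$ is a single disc. Discard these discs. The complementary pieces of $B$ remain balls.

Subdivide each face of $\mathcal T$ by the surviving arcs from both sides, adding further arcs so that all the pieces are discs. Insert $Y$ with its cell structure, cut along the $O(t)$ cross-sections where it meets $\Sigma$. The result is a decomposition into balls of polynomial total complexity. Coning the cells and subdividing twice gives the refinement. ∎

## 5. Certifying hyperbolic pieces

**Proposition 5.1.** *Let $(N,P)$ be hyperbolic, and let $g$ be a boundary identification from $(N,P)$ to $(N',P')$ that extends. Then $g$ is short, and the statement that it extends is certifiable.*

*Proof.* The certificate consists of the following.

1. A cell complex $\mathcal Y$, with a family $c$ of disjoint arcs and curves in its boundary.
2. Refinements of the two triangulations, with subcomplexes $Y$ and $Y'$ that refine $\mathcal Y$ and miss $P$ and $P'$. These determine a homeomorphism $\psi\colon Y\to Y'$.
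3. A certificate that the exterior $E$ of $DY$ in $DN$ is a compression body, with outer boundary $\partial DY$ and inner boundary $\partial DN$. The same is given for the exterior $E'$ of $DY'$.
4. Certificates that each component of the doubled family $Dc$ is contractible in $E$ and in $E'$.

The verifier checks these and also makes the following checks.

- The map $\psi$ preserves orientation and sends $Y\cap\partial N$ to $Y'\cap\partial N'$.
- Every component of $\partial_0N$ meets $Y$, and $\psi$ induces the bijection specified by $g$.
- The family $Dc$ consists of disjoint simple closed curves, and surgering $\partial DY$ along them gives only spheres and tori.
- The doubles of $\psi$ and $g$ together carry the kernel of $H_1(\partial E;\mathbb Q)\to H_1(E;\mathbb Q)$ to the corresponding kernel for $E'$.

**Claim 1.** *A short certificate exists.*

Identify $N'$ with $N$ by a homeomorphism inducing $g$. Apply Proposition 4.4, and let $c$ be the intersection of $\mathcal K$ with the frontier of $Y$. By (K3), the doubled sheets are discs that cut $E$ into balls, solid tori and collars of $\partial DN$. So all the stated properties hold.

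For (3), supply the discs of Proposition 2.2(2). The verifier checks that their boundaries lie on $\partial DY$, and cuts along them by Lemma 2.3. It then uses Theorem 2.1(1) to check that the pieces are balls and one copy of $T^2\times I$ for each component of $\partial DN$. For (4), use Theorem 2.1(2).

Each class in $H_1(\partial DN)$ is homologous in $E$ to a class in $\partial DY$, and $H_1(\partial DN)$ injects into $H_1(E)$. So the kernel condition determines $g$ on homology from $\psi$ by linear algebra. Hence $g$ is short.

**Claim 2.** *If the verifier accepts, then $g$ extends.*

By the equivariant Dehn lemma [MY2], $Dc$ bounds a family of disjoint discs in $E$ that is invariant under the reflection. The same holds in $E'$. Extend the double of $\psi$ equivariantly over these discs.

The complementary pieces are compression bodies whose outer boundaries are spheres or tori. So they are balls, solid tori or copies of $T^2\times I$. The first homology of each piece injects into that of $E$. The kernel condition therefore shows that corresponding pieces have the same type and that meridians correspond. It also shows that the map induced across each copy of $T^2\times I$ is the double of $g$.

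So $\psi$ extends over every piece. For a pair of pieces exchanged by the reflection, extend over one and reflect. On an invariant piece the reflection is standard [MS]. Its half in $N$ is a half-ball, a half-disc times a circle, a disc times an interval, or an annulus times an interval. In each case the map on the frontier extends over that half.

We obtain an equivariant homeomorphism $DN\to DN'$. Its restriction to $N$ induces $g$. ∎

## 6. Certifying fibered pieces

### 6.1. Seifert pieces

Jackson's theorem certifies the homeomorphism type of a Seifert fibered space with boundary. We also need to control the orientation and the boundary, which we do using her vertical annuli.

**Proposition 6.1.** *Let $N$ be Seifert fibered with $P=\partial N\neq\emptyset$. If a boundary identification $g$ from $N$ to $N'$ extends, then this is certifiable.*

*Proof.* For the solid torus and $T^2\times I$, use Theorem 2.1(1). Here $g$ extends exactly when it preserves the kernel of $H_1(\partial N)\to H_1(N)$.

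For $K\tilde\times I$, use Theorem 2.1(1) and the fibration over the Möbius band. Its fiber is the boundary slope that is trivial in rational homology.

Otherwise the fibration is unique, and we supply the annuli of Proposition 2.2(5). The verifier cuts along them and certifies that the pieces are solid tori in which the cores of the annuli are essential and not meridians. This proves that $N$ is Seifert fibered.

Homology in the oriented solid tori gives the invariants $(\alpha_i,\beta_i\bmod\alpha_i)$ of the singular fibers. Counting the solid tori and annuli gives the Euler characteristic of the base. The boundaries of the annuli give the fiber slope on each boundary torus, which is short and computable in polynomial time [AHT, EN].

The certificate also contains the character $w\colon\pi_1(N)\to\{\pm1\}$ that records reversal of the fiber $f$. Among characters trivial on $\partial N$, it is the only one for which $f\ne0$ in $H_1(N;\mathbb Q_w)$. So it can be checked. It is trivial exactly when the base is orientable. Put
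$$\Lambda=\ker\big(H_1(\partial N;\mathbb Q_w)\to H_1(N;\mathbb Q_w)\big).$$

The same data are supplied for $N'$. The verifier checks that the bases and the invariants of the singular fibers agree, that $g$ preserves fiber slopes, and that $g(\Lambda)=\Lambda'$. If $w$ is non-trivial, the last condition involves a choice of sign on each boundary torus, and these signs are part of the certificate.

These conditions are necessary. Conversely, suppose that they hold. The classification of Seifert fibrations gives a fiber-preserving homeomorphism inducing the required bijection of boundary tori. On the $j$-th torus it differs from $g$ by a sign $\epsilon_j$ and a $k_j$-fold twist along the fiber.

In suitable bases $(s_j,f_j)$, the space $\Lambda$ is spanned by the differences $f_i-f_j$ and one vector $\sum_js_j+\nu f_1$. So $g(\Lambda)=\Lambda'$ gives $\sum k_j=0$. If the base is orientable, it also shows that all the $\epsilon_j$ are equal.

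Twists along vertical annuli realise any vector $(k_j)$ with sum zero. Reversing both the base and the fiber changes all the signs. If the base is non-orientable, sliding one boundary circle around a one-sided curve changes one sign. Hence $g$ extends. ∎

For a Seifert piece, the *fiber slope* on a boundary torus means the one used above. If $N$ is a solid torus or $T^2\times I$ and $P$ contains annuli, we use their slope instead.

**Lemma 6.2.** *Let $h$ be a homeomorphism between Seifert pieces, other than $T^2\times I$ with $P=\partial N$. Suppose that its matrices are short on some of the boundary tori. Then $h$ can be altered away from those tori so that all its matrices are short. The alteration does not change the induced bijections of tori, annuli or circles.*

*Proof.* For a solid torus, the matrix is determined by the meridian and the fiber slope. Otherwise $h$ preserves the short fiber slopes. Twist along vertical annuli joining the remaining tori until all but one of their matrices are short. The last matrix is then determined by the fiber slope and by $\Lambda$. ∎

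**Corollary 6.3.** *If a boundary identification between Seifert pieces extends, then this is certifiable.*

*Proof.* For each boundary torus containing annuli of $P$, supply a short matrix, using Lemma 6.2. The verifier checks that it is compatible with the slope and cyclic order of the circles of $\partial P$, and with their given bijection. Then apply Proposition 6.1. ∎

### 6.2. Hyperbolic base orbifolds and $I$-bundles

**Proposition 6.4.** *Let $M$ be a closed Seifert fibered space with hyperbolic base. This fact is certifiable. If $M'$ is homeomorphic to $M$, then that is also certifiable.*

*Proof.* Apply Proposition 4.4 in case (S), and take one component of $Y$. This gives short refinements of both triangulations, containing corresponding simplicial solid tori that are neighbourhoods of a regular fiber. The verifier checks that they are solid tori and finds their meridians.

Their exteriors are related by a homeomorphism that matches the meridians and the fiber slopes, so its matrix is short. Certify it by Proposition 6.1. Since it matches the meridians, it extends over the solid tori.

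The same data give the fibration of the exterior. Checking that the meridian is not a fiber shows that $M$ is Seifert fibered, and determines its base orbifold. ∎

**Proposition 6.5.** *If a boundary identification between $I$-bundle pieces extends, then this is certifiable.*

*Proof.* Check that $\chi(\partial_0N)<0$. Certify that $DN$ is Seifert fibered with hyperbolic base, using Proposition 6.4 or the proof of Proposition 6.1.

By [MS], the reflection then preserves a Seifert fibration. Its fixed surface has negative Euler characteristic, so it is horizontal. The reflection therefore preserves and reverses every fiber, and $N$ is an $I$-bundle with vertical boundary $P$. Do the same for $N'$.

The bundle is determined by $\chi(N)$ and the numbers of components of $P$ and of $\partial_0N$. If $\partial_0N$ is connected, the base is non-orientable and every boundary identification extends. Otherwise the bundle is a product. In that case $g$ extends exactly when its bijection of circles is compatible with its bijection between the two components of $\partial_0N$. ∎

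### 6.3. Flat and Nil manifolds

**Proposition 6.6.** *Let $M$ be a closed flat or Nil manifold. If $M'$ is homeomorphic to $M$, then this is certifiable.*

*Proof.* For an integer $e$, let $G_e$ be $\mathbb R^2\times\mathbb R$ with the product
$$(v,z)(v',z')=\big(v+v',\ z+z'+\tfrac e2\det(v,v')\big).$$
It acts on itself by affine maps of determinant one. The certificate consists of the following.

1. For each manifold, a cover of degree at most six, and a normal torus that cuts this cover into $T^2\times I$.
2. A group $\Pi$ of rational affine maps of determinant one. It is given by a normal subgroup $\Pi_0<G_e$ generated by $(1,0,z_1)$, $(0,1,z_2)$ and $(0,0,1)$, and by $m\le6$ coset representatives.
3. A $\Pi$-valued 1-cocycle on each triangulation, of algebraic volume $1/m$.

The *algebraic volume* is the sum of the signed volumes of the affine tetrahedra determined by the cocycle and the orbit of the origin. Each element of $\Pi_0$ is uniquely an ordered product of powers of the three generators, so membership is easy to test. Thus all the data can be checked in polynomial time.

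**Claim 1.** *If the verifier accepts, then $M$ and $M'$ are homeomorphic.*

By (1), $M$ is irreducible, and $\pi_1(M)$ is torsion-free and virtually polycyclic of Hirsch length three. The group $\Pi$ acts properly on $\mathbb R^3$ with covolume $1/m$.

The volume of the cocycle is non-zero, so the image of $\pi_1(M)$ has finite index in $\Pi$. The image therefore has Hirsch length three, so the kernel is finite and hence trivial. The volume is then $\pm1/m$ times the index. So the cocycle gives a homotopy equivalence $M\to\mathbb R^3/\Pi$ of degree one.

The same holds for $M'$. Homotopy equivalences between closed aspherical 3-manifolds are homotopic to homeomorphisms [AFW, Chapter 2], which proves the claim.

**Claim 2.** *A short certificate exists.*

The holonomy group $\Psi$ has order at most six, and the corresponding cover $\tilde M$ is a circle bundle over the torus. Every essential torus in $\tilde M$ is the fiber of a torus bundle. So Proposition 2.2(4) gives (1).

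If $M$ is flat, take $\Pi$ from a fixed finite list of Bieberbach groups, and put $\Omega=\Pi$.

If $M$ is Nil, then $\pi_1(M)$ is an extension by $\mathbb Z$ of a wallpaper group $\Omega$. Take $\Omega$ from a fixed finite list, with lattice $\mathbb Z^2$. Let $e$ be the Euler number of $\tilde M$. It is short, since $|e|$ is the order of the torsion of $H_1(\tilde M)$. Let $A\in\Psi$ act on $G_e$ by $(v,z)\mapsto(Av,\det(A)z)$.

A real extension class of $\Omega$ is determined by its restriction to the lattice. So $\pi_1(M)$ embeds in $G_e\rtimes\Psi$ over $\Omega$, with fiber $(0,0,1)$. We choose the sign of $e$ to respect orientation. Lift fixed generators of $\Omega$ so that their $z$-coordinates lie in $[0,1)$. The relations then give a short linear system for these coordinates, and we replace them by a short rational solution. This gives (2).

Next we find a short $\Omega$-valued cocycle. The lattice of $\Omega$ is $H_1(\tilde M)$ modulo torsion. Smith normal form gives a basis in which the generating edge loops of $\tilde M$ have short coordinates. A further short change of basis, to one that is Minkowski-reduced for an invariant form, makes the matrices of $\Psi$ bounded.

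Averaging the factor set of the extension over $\Psi$ now gives a short affine action of $\pi_1(M)$, with translation parts in $\frac1{|\Psi|}$ times the lattice. Its image is one of finitely many groups. So one of finitely many fixed conjugations turns it into a short surjection onto $\Omega$, with the correct kernel.

This surjection differs by an automorphism of $\Omega$ from the one induced by an orientation-preserving isomorphism $\pi_1(M)\to\Pi$. There is a fixed finite-index subgroup of $\mathrm{Aut}(\Omega)$ whose elements lift to orientation-preserving automorphisms of $\Pi$. In the flat case, take the orientation-preserving automorphisms. In the Nil case, take those acting trivially on the twisted group $H^2(\Omega;\mathbb Z)$, which has rank one, and recall that Nil manifolds have no orientation-reversing homotopy equivalences. After composing with one of finitely many fixed automorphisms, our surjection is therefore induced by an orientation-preserving isomorphism.

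This completes the flat case. In the Nil case, the lifts of the cocycle to $\Pi$ are parametrised by one integer for each edge. The cocycle relations and the volume equation are linear in these integers. They have a solution, and so they have a short one. The same argument applies to $M'$. ∎

### 6.4. Elliptic manifolds

**Proposition 6.7.** *Let $M$ be elliptic. If $M'$ is homeomorphic to $M$, then this is certifiable.*

*Proof.* Theorem 2.1(3) certifies that $M'$ is homeomorphic to $M$ or to $-M$, so only the orientation is in question. If $|\pi_1(M)|\le2$, there is nothing to prove.

If $|\pi_1(M)|>2$ is not divisible by four, then $M$ is a lens space that is not a prism manifold. Such a lens space has a core curve in the 1-skeleton of the 86th barycentric subdivision [LS, Theorem 1.5]. Certify that its exterior is a solid torus, and read off the oriented lens space from the two meridians. Do the same for $M'$.

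For the remaining cases we use a sign. Let $N$ be a rational homology sphere for which the 2-primary part of $H_1(N)$ is cyclic of order $2^k\ge4$. The self-linking of a generator of this part is $u/2^k$, and we put $s(N)=u\bmod4$. This is well defined, it is computable from the cup product and the Bockstein, and $s(-N)=-s(N)$. If $s(M)$ is defined, it suffices to check that $s(M)=s(M')$.

Otherwise, $M$ is covered with degree at most thirty by a lens space of order divisible by four. To see this, consider the two possibilities.

- The prism manifold $P(a,b)$ is double covered by a lens space of order $2ab$ [LS, §2]. If $ab$ is odd, its first homology is $\mathbb Z/4a$, so $s(M)$ is defined.
- For a platonic manifold, take the preimage in $\pi_1(M)$ of a subgroup of order two in the base orbifold group.

Supply such covers of $M$ and $M'$, of the same degree and with the same sign, and certify that they are lens spaces.

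To justify this test, note that an element of order four acting freely on $S^3$ is left or right multiplication by a unit imaginary quaternion. The product of one of each kind has a fixed point. So all elements of order four in $\pi_1(M)$ are of the same kind. This kind determines $b\bmod4$ for every cover $L(a,b)$ with $4\mid a$. Hence all such covers of a given degree have the same sign, and this sign changes with the orientation of $M$. ∎

## 7. 3-manifold homeomorphism is in NP

To assemble the pieces, the verifier must compute the gluing maps along the canonical tori, which may have exponential weight. The next lemma shows that polynomially many normal discs suffice for this.

Call a normal disc *$k$-deep* if there are at least $k$ discs of the same type on each side of it in its tetrahedron. At most $10kt$ discs are not $k$-deep.

**Lemma 7.1.** *Let $M$ be irreducible and $\partial$-irreducible, and let its canonical surface $F$ be normal and of least weight. There is $k=O(t^2)$ such that, in each torus $F_0$ of $F$, the union of the discs that are not $k$-deep carries $H_1(F_0)$.*

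*Proof.* Suppose not. Then $F_0$ contains an essential simple closed curve $c_0$ that runs only through $k$-deep discs, visiting each at most once. Moving across parallel discs gives essential curves $c_j$ in $F$ for $|j|\le k$. Consecutive curves are joined by an annulus running through the slabs between parallel discs.

We claim that a vertical arc of one of these annuli cannot be homotoped into $F$ within its piece, fixing its endpoints. Suppose that it can. The annulus follows a homotopically essential closed walk through the slabs, and this walk contains an essential simple cycle. Over that cycle lies an embedded annulus or Möbius band $A$. It misses the 1-skeleton, and its vertical arcs are also homotopic into $F$.

If $A$ were a Möbius band, its boundary would be a square in the fundamental group of a component of $F$. This is impossible for an essential simple curve in a torus or annulus. So $A$ is an annulus, and it is parallel to an annulus $A'\subset F$.

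The curves $\partial A$ cross each normal arc at most once in total. So a normal arc that enters $A'$ ends inside it, and $A'$ has positive weight. Replacing $A'$ by $A$ gives an isotopic surface of smaller weight. This contradiction proves the claim.

The claim persists in $DM$, which retracts onto $M$. So the curves $c_j$ determine a path of $2k+1$ distinct edges in the Bass–Serre tree of $DM$, fixed by the class of $c_0$. Unless $M$ is a Sol manifold, this action is 4-acylindrical [WZ]. Thus $k=3$ gives a contradiction.

If $M$ is Sol, then $F=F_0$, and $[c_{2i}]=U^i[c_0]$ for some $U\in SL_2(\mathbb Z)$ with $|\mathrm{tr}\,U|\ge3$. So $c_0$ and $c_{2i}$ have intersection number at least $2^{i-1}$. But each $c_j$ visits each normal disc at most twice, and there are only $2^{O(t^2)}$ discs. This is a contradiction for some $k=O(t^2)$. ∎

**Proposition 7.2.** *Let $M$ be irreducible, $\partial$-irreducible and not a ball. If there is a homeomorphism $M\to M'$ inducing a given bijection of boundary components, then this is certifiable.*

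*Proof.* Closed Seifert fibered spaces are covered by Propositions 6.4, 6.6 and 6.7, and $T^2\times I$ by Theorem 2.1(1). Otherwise the certificate consists of the following.

1. Normal surfaces $F\subset M$ and $F'\subset M'$, made of annuli and tori, with discs marked as in Lemma 2.3. In each torus the marked discs carry the first homology.
2. A bijection between the pieces, and a boundary identification for each pair of corresponding pieces.
3. Certificates that these boundary identifications extend.

The verifier cuts along $F$ and $F'$. From the two copies of the marked discs it computes the gluing matrix on each torus, and the gluing of boundary circles on each annulus. It checks that the boundary identifications commute with these gluings and induce the given bijection of boundary components. If so, the homeomorphisms of the pieces can be isotoped to agree along $F$, and they combine to give the required homeomorphism.

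For existence, take least-weight canonical surfaces, and a homeomorphism $h$ taking $F$ to $F'$. Lemma 7.1 supplies the marked discs. Proposition 5.1, Corollary 6.3 and Proposition 6.5 supply (3), provided that the matrices of $h$ are short. We check this in each case.

- On a torus bounding a hyperbolic piece, use Proposition 5.1.
- On a torus of $F$ between Seifert pieces, when $M$ is not a torus bundle, the fiber slopes on the two sides are distinct and short. Since $h$ preserves both, its matrix is short.
- On the tori of $\partial M$ in Seifert pieces, alter $h$ using Lemma 6.2.

There remains the case of a Sol torus bundle. Here the matrix of $h$ conjugates one short hyperbolic matrix $U$ to another, and we may multiply it by a power of $U$. The axes of both matrices in $\mathbb H^2$ pass within polynomial distance of a fixed basepoint, and their translation lengths are polynomially bounded. So some such multiple moves the basepoint a polynomial distance, and is therefore short. ∎

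*Proof of Theorem 1.1.* The certificate may specify orientations and match up components. So it suffices to certify an orientation-preserving homeomorphism between connected manifolds $M$ and $M'$. The verifier checks that they have the same number of boundary spheres, and caps these off.

*Spheres.* Supply the spheres of Proposition 2.2(1) in each manifold. Cut along them and cap off the new boundary. The manifold is the connected sum of the resulting oriented pieces and copies of $S^1\times S^2$. The number of these copies is the number of spheres, minus the number of pieces, plus one.

Certify and discard the pieces that are 3-spheres. Check that the numbers of copies of $S^1\times S^2$ agree, and supply a matching of the remaining pieces. Homeomorphisms between matched pieces give a homeomorphism $M\to M'$. Conversely, the Kneser–Milnor theorem shows that such a matching exists. So we may assume that $M$ is irreducible.

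*Discs.* Supply the discs of Proposition 2.2(2) and cut along them. Certify and discard the pieces that are balls. Label each boundary component of the remaining pieces by the component of $\partial M$ that it comes from.

Then $M$ is recovered by attaching one compression body for each component $S$ of $\partial M$. Its outer boundary is $S$, and its inner boundary is the union of the components labelled $S$. Relative to its inner boundary, it is determined by the genus of $S$.

So it suffices to supply a genus-preserving bijection between the components of $\partial M$ and $\partial M'$, and homeomorphisms between the remaining pieces that respect the labels. These exist by the uniqueness of the characteristic compression body [Bo1], and Proposition 7.2 certifies them.

Each stage enlarges the triangulations at most polynomially, and the number of nested stages is bounded. So the certificate has polynomial size and is verified in polynomial time. ∎

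## Appendix A. Proof of Lemma 2.3

The surface $F$ cuts each tetrahedron into at most six pieces that are not slabs between parallel discs, together with slabs. Call a piece *explicit* if it is not a slab, or if it is a slab adjacent to a marked disc. There are polynomially many explicit pieces. They and their face identifications can be read off from the normal coordinates.

Thicken the explicit pieces slightly. The rest of $M\backslash\backslash F$ is an $I$-bundle whose horizontal boundary lies in the copies of $F$. By our assumption on the marking, every component of its base, and every boundary circle of its base, is adjacent to an explicit piece. So the base has polynomially many boundary circles. The components of $F$ have genus at most one, so the Euler characteristic of the base is polynomially bounded.

The orbit-counting algorithm of Agol, Hass and Thurston [AHT] determines the topological type of each component of the bundle and how it is attached. This is done exactly as in [L2, Theorem 9.2]. Replace each component by a standard triangulated copy, as in [HH, Proposition 13] and [Ja, Appendix B].

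The result is homeomorphic to $M\backslash\backslash F$ by a map that is the identity on the explicit pieces. Those pieces contain both copies of every marked disc. They also meet every component of $M\backslash\backslash F$ and every component of $\partial M\backslash\backslash\partial F$. So they retain the orientation and all the required labels. ∎
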